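# Geometry of fibrations and flows in higher dimensions: pseudo-Anosov monodromy and continuous extension of non-hyperbolic leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a finite volume hyperbolic manifold of any dimension which fibers over the circle. Suppose that the monodromy is a pseudo-Anosov homeomorphism of a non-positively curved flat cone-manifold. We prove that the lifted fibers extend continuously to their CAT(0) boundaries, and that the extension is an equivariant map onto the sphere at infinity. The theorem applies to the fibered hyperbolic 5-manifold whose monodromy was described by Martelli, and gives a Cannon–Thurston map onto the 4-sphere. It also holds for compact mapping tori with Gromov hyperbolic fundamental group. The fibers are not assumed to be hyperbolic in any sense, and in the examples they contain flat planes. The main tool is a sharp convexity inequality for the distance between two flow lines.

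## 1. Introduction

Cannon and Thurston [CT] proved that the fiber of a closed hyperbolic 3-manifold, lifted to $\mathbf H^3$, extends continuously to its circle at infinity. The extension is a group invariant curve filling the 2-sphere. Fenley [Fe] established this *continuous extension property* for foliations almost transverse to quasigeodesic singular pseudo-Anosov flows. Both proofs rely on the leaves being hyperbolic planes.

Hyperbolic manifolds which fiber over the circle are now known in dimension 5, by Italiano, Martelli and Migliorini [IMM], and in dimension 7, by Guo [Gu]. In dimension 5, Martelli [Ma] found a pseudo-Anosov representative of the monodromy. So there is again a foliation with a transverse pseudo-Anosov flow. The leaves are now CAT(0) spaces with flat planes, and they are not hyperbolic even relative to their cusps. The purpose of this article is to prove the continuous extension property in this situation.

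The setting is the following, with precise definitions in section 3. Let $\varphi$ be a pseudo-Anosov homeomorphism of a compact flat cone-manifold $\overline N$. Remove a finite, possibly empty, set of *cusp points* to get $N$, and let $M$ be the mapping torus of $\varphi|_N$. The universal cover $F$ of $N$ is a leaf of the lifted fibration of $\widetilde M$. Its metric completion $Y$ is obtained by adding the lifted cusp points.

We call $\varphi$ *non-positively curved* if $Y$ is CAT(0). In that case $Y$ has a visual boundary $\partial Y$, and $Y\cup\partial Y$ carries the cone topology. Put $\partial_\infty F=(Y\cup \partial Y)-F$.

**Main theorem.** *Let $\varphi$ be a non-positively curved pseudo-Anosov homeomorphism, in any dimension. Suppose that one of the following holds:*

*(a) there are no cusp points and $\pi_1(M)$ is Gromov hyperbolic;*

*(b) $M$ is a complete hyperbolic manifold of finite volume.*

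*Let $S_\infty$ be the Gromov boundary of $\pi_1(M)$ in case (a), and the sphere at infinity in case (b). Then the inclusion $F\to\widetilde M$ extends to a continuous map*
$$\Psi: F\cup\partial_\infty F\longrightarrow \widetilde M\cup S_\infty .$$
*The group $\pi_1(M)$ acts on $\partial_\infty F$, and $\Psi$ maps $\partial_\infty F$ equivariantly onto $S_\infty$.*

Martelli [Ma, Theorem 6] constructs a pseudo-Anosov homeomorphism of a 4-dimensional cone-manifold for which $M$ is a finite volume hyperbolic 5-manifold. The cone-manifold is locally CAT(0) away from the cusp points. For a suitable finite cover of $N$ the completion is locally CAT(0) at the cusp points too, and this is his solution of Gromov's flat closing problem [Ma, Corollary 3]. See [St] for a survey. A cover of a CAT(1) link is CAT(1), so $Y$ is CAT(0). Hence:

**Corollary A.** *The fibration of Martelli's hyperbolic 5-manifold has the continuous extension property. The ideal boundary of a lifted fiber maps continuously and equivariantly onto $S^4$.*

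Case (a) can be stated in terms of groups.

**Corollary B.** *Let $\varphi$ be a pseudo-Anosov homeomorphism of a compact, locally CAT(0) flat cone-manifold with universal cover $Y$. If the mapping torus group $\Gamma$ is hyperbolic, then there is a surjective Cannon–Thurston map $\partial Y\to\partial\Gamma$.*

This applies to the non-hyperbolic normal subgroups of hyperbolic groups obtained, as in [IMM], by filling the cusps of finite covers of the manifold in Corollary A.

The proof depends on a description of how the flow distorts the leaves. Let $d_t$ be the metric on $Y$ in which unstable lengths are multiplied by $e^t$ and stable lengths by $e^{-t}$. These metrics assemble into a singular Sol metric on $X=Y\times\mathbf R$.

**Theorem C.** *Let $\varphi$ be a non-positively curved pseudo-Anosov homeomorphism.*

1. *For any $x,y\in Y$, the quantity $e^td_t(x,y)$ is a convex function of $e^{2t}$. There are pseudo-metrics $d_u,d_s$ on $Y$ with*
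$$\max(e^td_u,\,e^{-t}d_s)\ \le\ d_t\ \le\ e^td_u+e^{-t}d_s .$$
2. *In cases (a) and (b), the space $Y\cup\partial Y$ is the same for all the metrics $d_t$.*
3. *In cases (a) and (b), there is $C$ so that a geodesic of $X$ from $(x,0)$ to $(y,0)$ stays in the region $|t|\le\log^+ d_0(x,y)+C$.*

We only treat fibrations, and only monodromies of this form. Beyond surfaces, all the examples we know come from Martelli's map.

Section 2 reviews earlier work and outlines the proof, and section 3 has the definitions. The three parts of Theorem C are proved in sections 4, 5 and 6. The main theorem is proved in section 7, and section 8 lists some questions.

## 2. Earlier work and strategy of the proof

In dimension 3, the theorem of Cannon and Thurston was extended to punctured fibers by Bowditch [Bo1] and to all surface Kleinian groups by Mj [Mj]. For foliations there is Fenley's theorem, recently reproved and refined by Fenley, Landry and Taylor [FLT]. Frankel [Fr] constructed sphere filling curves for all quasigeodesic flows.

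In group theory, Mitra [Mi] proved that a hyperbolic normal subgroup of a hyperbolic group has a Cannon–Thurston map. Mj and Pal [MP] proved a relative version. Such maps need not exist for general hyperbolic subgroups [BR].

These results assume that the leaf is hyperbolic, or hyperbolic relative to its cusps. Mitra's method shows why. Given two flow lines, join them by a geodesic in every leaf. The union is called a *ladder*. Geodesics in nearby leaves fellow travel by the Morse lemma, and nearest point projections to them fit together into a coarse retraction. Neither step is available when the leaves contain flats.

Our proof has four steps.

First we compare the lengths of geodesics in different leaves, by a calibration argument. A geodesic splits its length into an unstable energy and a stable energy, and each energy gives a lower bound for the distance in every other leaf.

Second we use hyperbolicity of the ambient space. The product of an unstable length and a stable length is invariant under the flow, so the linear isoperimetric inequality bounds the corresponding areas. It follows that a geodesic can be bypassed cheaply only where it is almost stable or almost unstable. Testing loops against pairs of Lipschitz functions is a device used by Wenger [We]. The resulting picture of the asymptotic cones is of the tree-graded kind studied by Druţu and Sapir [DS].

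Third we consider the points of a ladder where stable behavior changes to unstable behavior. These sets form slim triangles, although geodesic triangles in the leaves do not. An argument of Bowditch [Bo2] then shows that they follow ambient geodesics. This gives the height bound in Theorem C.

Finally the height bound gives a summable estimate for visual size along a geodesic of the leaf, in the manner of Floyd [Fl] and Karlsson [Ka]. It matters here that the coefficient of the logarithm is 1.

## 3. Preliminaries: pseudo-Anosov homeomorphisms of cone-manifolds

We use flat cone-manifolds in the sense of Thurston and McMullen [Mc]. Every point $z$ has a *cone neighborhood*, isometric to a ball about the apex of a Euclidean cone $C_z$. Its link is a connected spherical cone-manifold, not necessarily a sphere.

A compact flat cone-manifold has finitely many strata, each a flat manifold, and the singular strata have codimension at least 2. Near a point of a stratum, the space is the product of a ball in the stratum with a cone. There is a finite triangulation by Euclidean simplices compatible with the strata.

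**Definition 3.1** (compare [Ma]). A homeomorphism $\varphi$ of $\overline N$ is *pseudo-Anosov* if:

- it permutes the strata and is locally affine on them;
- the regular stratum has a $\varphi$-invariant, parallel, orthogonal splitting $E^u\oplus E^s$;
- for some $\tau>0$, it multiplies lengths in $E^u$ by $e^\tau$ and lengths in $E^s$ by $e^{-\tau}$.

The cusp points are a chosen $\varphi$-invariant set of zero-dimensional strata.

Let $q_u,q_s$ be the squared norms of the two components of a vector, and put
$$g_t=e^{2t}q_u+e^{-2t}q_s .$$
Let $d_t$ be the corresponding length metric on $Y$. Then $d_{t'}\le e^{|t-t'|}d_t$. Each $(Y,d_t)$ is a Euclidean complex with finitely many shapes. So it is complete and geodesic, and geodesics are finite unions of straight segments [BH, I.7].

From now on $\varphi$ is non-positively curved. Let $A_\delta$ be the linear map equal to $e^\delta$ on $E^u$ and $e^{-\delta}$ on $E^s$.

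**Lemma 3.2.** *The tangent space of every stratum is invariant under $A_\delta$. Every cone $C_z$ has a flow $h_\delta$, equal to $A_\delta$ in linear coordinates centered at the apex, with $h_\delta^*g_t=g_{t+\delta}$. Every metric $d_t$ is CAT(0).*

*Proof.* On a stratum, $q_u$ is a parallel form. Let $\mu\in[0,1]$ be one of its eigenvalues with respect to $g_0$. Applying $\varphi$ multiplies $\mu/(1-\mu)$ by $e^{4\tau}$. There are finitely many strata, so $\mu$ is $0$ or $1$. This is the first assertion.

On the regular part of $C_z$, take the unstable component of the radial vector field minus its stable component. Near a regular point, write positions as $w+n$, where $w$ lies in a nearest singular stratum and $n$ is normal to it. The value of the field at $w$ is tangent to the stratum. So along a flow line the distance to the singular set decreases at most exponentially, in either time direction. The flow is therefore complete on the regular part. It satisfies $h_\delta^*g_t=g_{t+\delta}$ and extends to the completion.

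In particular $(Y,d_t)$ is locally isometric to $(Y,d_0)$. Being complete and simply connected, it is CAT(0). ∎

Write $[x,y]_t$ for the $d_t$-geodesic from $x$ to $y$. Besides convexity of the metric, we use two consequences of triangle comparison in a CAT(0) space.

**(F1)** If $d(x,z)+d(z,y)\le d(x,y)+\eta$, then $z$ is within $\sqrt{\eta\,(d(x,y)+\eta)}$ of $[x,y]$. In particular $[x,y]_t$ varies continuously with $t$.

**(F2)** If a geodesic stays at distance at least $r$ from $m$, then its radial projection to the sphere of radius $r$ about $m$ has length at most $\pi r$. Indeed, by Alexandrov's lemma, the comparison angles at $m$ of the pieces of any subdivision add up to at most $\pi$.

### The ambient space

Let $X=Y\times\mathbf R$ with the length metric $g_t+dt^2$. The coordinate $t$ is the *height*. Vertical lines are geodesics. The group $\pi_1(M)$ acts cocompactly by isometries, a lift of $\varphi$ acting by $(x,t)\mapsto(\widetilde\varphi x,t-\tau)$. We identify $Y$ with $Y\times\{0\}$.

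When $X$ is not proper, a geodesic of $X$ means a path which minimizes length up to a small additive error. This affects only constants.

In case (a), $X$ is quasi-isometric to $\pi_1(M)$, so it is Gromov hyperbolic. Case (b) without cusps is contained in case (a).

In case (b) with cusps, $\widetilde M=\mathbf H^n$ is the complement in $X$ of the *cusp lines* $\{c\}\times\mathbf R$. Let $H\subset\mathbf H^n$ be the complement of an invariant family of disjoint open horoballs. Then $X$ is equivariantly quasi-isometric to the space obtained from $H$ by attaching, along each horosphere, the mapping cylinder of the height function. This is a *partial electrocution* in the sense of Mj and Reeves. We use the following facts. The first two are the basic lemmas on partial electrocution [MR, MP], and the third follows by further coning off the cusp lines [Fa].

**(E1)** $X$ is Gromov hyperbolic.

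**(E2)** There is $C$ so that, for $p,q\in H$, every point of $H$ on the hyperbolic geodesic from $p$ to $q$ is within $C$ in $X$ of any $X$-geodesic from $p$ to $q$.

**(E3)** A hyperbolic ray to a non-parabolic point contains points of $H$ arbitrarily far in $X$ from any given cusp line.

## 4. Stable and unstable distances

Let $\sigma$ be a $d_t$-geodesic with unit tangent $v$ and length $|\sigma|$. Its *unstable* and *stable energies* are
$$U(\sigma)=\int_\sigma e^{2t}q_u(v),\qquad S(\sigma)=\int_\sigma e^{-2t}q_s(v).$$
They are additive under subdivision, and $U(\sigma)+S(\sigma)=|\sigma|$.

**Proposition 4.1.** *Let $\sigma=[x,y]_t$. Then for every real $\delta$,*
$$d_{t+\delta}(x,y)\ \ge\ e^{\delta}\,U(\sigma)+e^{-\delta}\,S(\sigma).$$

*Proof.* We first treat small $\delta$. Inner products below are taken in $g_t$.

Subdivide $\sigma$ at points $x=z_0,\dots,z_k=y$. Arrange that each $[z_{i-1},z_i]$ is straight, has its interior in one stratum, and is covered by cone neighborhoods of its two ends. Let $v_i$ be its unit direction. Choose an interior point $m_i$ of it lying in both neighborhoods, and put $m_0=x$, $m_{k+1}=y$.

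In the CAT(0) cone $C_{z_i}$, the germ of $\sigma$ spans a geodesic line, or a ray if $i=0,k$. Let $P_i$ be the signed coordinate of the nearest point projection to it, with value $0$ at the apex. This function is 1-Lipschitz for $g_t$. By Lemma 3.2, the function $Q_i=P_i\circ h_\delta$ is 1-Lipschitz for $g_{t+\delta}$.

For small $\delta$, the geodesic $[x,y]_{t+\delta}$ is close to $\sigma$. Choose points $m_i'$ on it close to $m_i$, with $m_0'=x$ and $m'_{k+1}=y$. The arc from $m_i'$ to $m_{i+1}'$ lies in the cone neighborhood of $z_i$. Hence
$$d_{t+\delta}(x,y)\ \ge\ \sum_{i=0}^k\big(Q_i(m'_{i+1})-Q_i(m_i')\big)\ =\ \sum_{i=1}^k\big(Q_{i-1}(m_i')-Q_i(m_i')\big).$$

Near $m_i$ the space is the product of a ball in the stratum with a cone. Let $w_i$ be the stratum coordinate of $m_i'$, in affine coordinates developed along $[z_{i-1},z_i]$. The map $A_\delta$ preserves the tangent space of the stratum and its orthogonal complement. Therefore
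$$Q_{i-1}(m_i')=\langle v_i,A_\delta(w_i-z_{i-1})\rangle,\qquad Q_i(m_i')=\langle v_i,A_\delta(w_i-z_i)\rangle .$$
The unknown points $w_i$ cancel, and the sum equals
$$\sum_i\langle v_i,A_\delta(z_i-z_{i-1})\rangle=e^\delta U(\sigma)+e^{-\delta}S(\sigma).$$

This proves the inequality for small $\delta$, with equality at $\delta=0$. It says that $e^td_t(x,y)$, as a function of $e^{2t}$, has a local supporting line at every point. A continuous function with this property is convex, and then the supporting lines are global. This is the inequality for all $\delta$. ∎

The metrics $e^{-t}d_t$ decrease as $t$ increases, and the metrics $e^td_t$ decrease as $t$ decreases. Define pseudo-metrics
$$d_u=\lim_{t\to+\infty}e^{-t}d_t,\qquad d_s=\lim_{t\to-\infty}e^{t}d_t,\qquad u_t=e^td_u,\qquad s_t=e^{-t}d_s .$$
For a segment $\sigma$, write $u_t(\sigma)$ and $s_t(\sigma)$ for the values on its pair of endpoints.

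**Corollary 4.2.** *For every $d_t$-geodesic $\sigma$,*
$$U(\sigma)\le u_t(\sigma)\le\sqrt{|\sigma|\,U(\sigma)},\qquad S(\sigma)\le s_t(\sigma)\le\sqrt{|\sigma|\,S(\sigma)}. \tag{1}$$
*Consequently*
$$\max(u_t,s_t)\le d_t\le u_t+s_t, \tag{2}$$
*and for every subsegment $J$ of $\sigma$,*
$$u_t(J)\le\sqrt{|J|\,u_t(\sigma)},\qquad s_t(J)\le\sqrt{|J|\,s_t(\sigma)}. \tag{3}$$

*Proof.* For the lower bounds in (1), let $\delta\to\pm\infty$ in Proposition 4.1. For the upper bounds, use $\sigma$ as a competitor in the other metrics. This gives $u_t(\sigma)\le\int_\sigma e^t\sqrt{q_u(v)}$, and the Cauchy–Schwarz inequality applies. Now (2) follows from $U+S=|\sigma|$, and (3) from $U(J)\le U(\sigma)$ and $S(J)\le S(\sigma)$. ∎

This proves part 1 of Theorem C.

## 5. Asymptotic properties of geodesics in the leaves

From now on we are in case (a) or (b), so $X$ is Gromov hyperbolic.

**Lemma 5.1.** *There is $C$ with the following property. Let $f,g:Y\to\mathbf R$ be 1-Lipschitz for $u_t$ and $s_t$ respectively. Then for any loop of $d_t$-length $\ell$,*
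$$\Big|\oint f\,dg\Big|\le C(\ell+1).$$

*Proof.* Put the loop at height $t$ in $X$, and extend $f,g$ to be constant on vertical lines. By the linear isoperimetric inequality [BH, III.H.2], the loop is a sum of $O(\ell+1)$ loops of bounded length. On such a loop near height $t'$, the oscillation of $f$ is $O(e^{t-t'})$ and the variation of $g$ is $O(e^{t'-t})$. So each contributes a bounded amount. ∎

**Lemma 5.2.** *There is $C$ with the following property. Let $\sigma$ be a $d_t$-geodesic, $\beta$ a rectifiable path with the same endpoints, and $J$ a subsegment of $\sigma$. If $d_t(J,\beta)>5\sqrt{|J|\,|\sigma|}$, then*
$$U(J)\,S(J)\le C\,(|\sigma|+|\beta|+1).$$

*Proof.* Let $b=|J|$ and let $a_0$ be the first point of $J$. For $a\in\sigma$, let $U(a)$ and $S(a)$ be the signed energies from $a_0$ to $a$. We have
$$\int_J U\,dS+\int_J(U(J)-U)\,dS=U(J)S(J),$$
and reversing $\sigma$ exchanges the two integrals. So it suffices to bound the first.

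Define functions on $\sigma$ by
$$f=(b-|U-b|)_+,\qquad g=(b-|S|)_+ .$$
By the lower bounds in (1), they are 1-Lipschitz for $u_t$ and $s_t$ respectively. Extend $f$ to $Y$, with the same constant, by
$$f(z)=\max\Big(0,\ \sup_{a\in\sigma}\big(f(a)-u_t(a,z)\big)\Big).$$
Extend $g$ in the same way using $s_t$.

Before $a_0$ we have $f=0$. After $a_0$ the function $g$ is non-increasing. On $J$ we have $f=U$ and $dg=-dS$. Hence
$$-\int_\sigma f\,dg\ \ge\ \int_JU\,dS .$$

By the upper bounds in (1), $f(z)\ne0$ implies $u_t(a_0,z)\le b+\sqrt{2b|\sigma|}$. Likewise $g(z)\neq0$ implies $s_t(a_0,z)\le b+\sqrt{b|\sigma|}$. If both hold, then $d_t(a_0,z)\le5\sqrt{b|\sigma|}$ by (2). So along $\beta$ the function $g$ vanishes wherever $f\neq 0$, and $\int_\beta f\,dg=0$. Now apply Lemma 5.1 to the loop $\sigma\cup\beta$. ∎

The next proposition replaces the Morse lemma.

**Proposition 5.3.** *Let $\kappa=23/24$. For every $T$ there is $C_T$ so that the following holds. If $|t-t'|\le T$ and $z\in[x,y]_t$, then*
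$$d_t\big(z,[x,y]_{t'}\big)\le C_T\big(1+d_t(x,z)^{\kappa}\big).$$

*Proof.* Implied constants depend only on $T$. No constant depends on $t$, so we write the proof for $t=0$. Let $\sigma=[x,y]_0$, $\beta=[x,y]_{t'}$ and $L=|\sigma|$.

*Step 1: the bound with $L$ in place of $d_0(x,z)$.* We may assume that $L$ is large. Let $\sigma'=[a,a']$ be the closure of a component of the set of points of $\sigma$ at distance more than $6L^{5/6}$ from $\beta$. There is nothing to prove unless $|\sigma'|\ge L^{2/3}$.

Cover $\sigma'$ by $O(L^{1/3})$ subsegments $J$ of length $L^{2/3}$, with consecutive ones overlapping in at least half their length. By Lemma 5.2, $U(J)S(J)=O(L)$. So one of the two energies of $J$ is $O(L^{1/3})$. Because of the overlaps it is the same energy for all $J$, say the unstable one. Then $U(\sigma')=O(L^{2/3})$, and $d_u(a,a')=O(L^{5/6})$ by (1).

Choose $c,c'\in\beta$ within $6L^{5/6}$ of $a,a'$. Then $d_u(c,c')=O(L^{5/6})$. By (3), the arc $[c,c']_{t'}$ has $d_u$-diameter $O(L^{11/12})$. By (2), the metrics $d_0$ and $e^{t'}d_{t'}$ both differ from $d_s$ by $O(L^{11/12})$ on this arc. So every point $w$ of the arc satisfies
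$$d_0(c,w)+d_0(w,c')\le d_0(c,c')+O(L^{11/12}).$$
By (F1), the arc lies within $O(L^{\kappa})$ of $[c,c']_0$. It projects onto $[c,c']_0$, which in turn passes within $6L^{5/6}$ of every point of $\sigma'$. This finishes step 1.

*Step 2.* Let $r=d_0(x,z)$, and assume $r\ge1$. Let $z_k$ be the point of $\sigma$ at distance $2^kr$ from $x$, ending the sequence with $y$. Put $w_0=z$, and let $w_{k+1}$ be the $d_{t'}$-projection of $w_k$ to $[x,z_{k+1}]_{t'}$. Projections do not increase the distance to $x$, so each $w_k$ is within $O(r)$ of $x$.

By step 1, $z_k$ is within $O((2^kr)^\kappa)$ of $[x,z_{k+1}]_{t'}$. The point $w_k$ lies on $[x,z_k]_{t'}$, at a fraction $O(2^{-k})$ of its length. By convexity,
$$d_{t'}(w_k,w_{k+1})=O\big(2^{-k}(2^kr)^\kappa\big).$$
The sum over $k$ is $O(r^\kappa)$, and the last $w_k$ lies on $\beta$. ∎

Suppose that two $d_t$-geodesics from a base point stay within distance 1 of each other up to a large radius $r$. By Proposition 5.3, the $d_{t'}$-geodesics with the same endpoints are $o(r)$ apart at a radius comparable to $r$. By convexity they are close on a long initial segment. So the identity of $Y$ extends to a homeomorphism between the bordifications for $d_t$ and $d_{t'}$. This is part 2 of Theorem C. It follows that $\pi_1(M)$ acts on $Y\cup\partial Y$.

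## 6. Ladders and their mixed points

Let $p=(x,a)$ and $q=(y,b)$ be points of $X$. Their *ladder* is the set of $(z,t)$ with $z\in[x,y]_t$.

Fix $K\ge5$. The *tests* at a point $(z,t)$ of the ladder are the following objects, whenever they lie in the closed $d_t$-ball of radius $2K$ about $z$.

- Subsegments $J$ of $[x,y]_t$ of length $K$. The sign of $J$ is the sign of $u_t(J)-s_t(J)$.
- The endpoint $x$, with the sign of $t-a$, and the endpoint $y$, with the sign of $t-b$.

There is always at least one test. Call $(z,t)$ *positive* if all its tests are positive, *negative* if all are negative, and *mixed* otherwise. The positive and the negative points form disjoint open subsets of the ladder. Let $W(p,q)$ be the set of mixed points. It contains $p$ and $q$.

**Lemma 6.1.** *If $t>\max(a,b)$ and $s_t(x,y)\le1$, then all points of the ladder at height $t$ are positive. If $t<\min(a,b)$ and $u_t(x,y)\le1$, then all are negative.*

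*Proof.* In the first case a test segment has $s_t(J)\le\sqrt K$ by (3). So $u_t(J)\ge K-\sqrt K>\sqrt K$ by (2). The second case is symmetric. ∎

In particular, $W(p,q)$ has uniformly bounded diameter when $d_X(p,q)\le1$.

**Proposition 6.2.** *There are $K$ and $C$ so that, for all $p,q,r\in X$, the set $W(p,q)$ lies in the $C$-neighborhood of $W(p,r)\cup W(r,q)$.*

*Proof.* Suppose not. Then for each integer $K=i$ there are points $p_i,q_i,r_i$ and a point $(w_i,t_i)\in W(p_i,q_i)$ with the following property. Neither of the other two ladders has a mixed point $(z,t)$ with
$$|t-t_i|\le i,\qquad d_{t_i}(z,w_i)\le i^2 .$$

*Setup.* Measure heights from $t_i$, divide all distances in $Y$ by $i$, and take an ultralimit based at $w_i$. Statements about the index $i$ are meant for almost all $i$ with respect to the ultrafilter. We get a space $Y_\omega$ with CAT(0) metrics $d_t$ and pseudo-metrics $u_t,s_t$ satisfying (2) and (3). By Proposition 5.3, its geodesics, as sets, do not depend on $t$. By assumption, the second and third ladders have no mixed points at finite distance in the limit.

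Call a nondegenerate segment of $Y_\omega$ *unstable* if $d_s$ vanishes on its endpoints, and *stable* if $d_u$ does. By (3), these properties pass to subsegments. By (2), they exclude each other.

For $m\in Y_\omega$, let $\rho_p(m)$ be the limit of geodesics from points representing $m$ to the $Y$-coordinates of $p_i$. It is a point, a segment or a ray. It does not depend on the representatives, by convexity. It is the same for any bounded sequence of heights, by Proposition 5.3. Define $\rho_q(m)$ and $\rho_r(m)$ in the same way.

Say that $\rho_p(m)$ has *type $+$* if it begins with an unstable segment, or if it is a point and the height of $p_i$ tends to $-\infty$. Say that it has *type $-$* if it begins with a stable segment, or if it is a point and that height tends to $+\infty$. It may have neither type.

*Claim 1. Suppose two nondegenerate segments $[m,c]$ and $[m,c']$ meet only at $m$, and that $c,c'$ are joined by a path avoiding $m$. Then both begin with stable segments, or both begin with unstable segments.*

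Suppose first that their union $\sigma$ is a geodesic. Replace the path by a geodesic polygon $\beta$ avoiding $m$. Let $J$ be a neighborhood of $m$ in $\sigma$, so short that $d_0(J,\beta)>5\sqrt{|J||\sigma|}$. Apply Lemma 5.2 to approximations of $\sigma,\beta,J$ in $Y$. The bound there is $O(i)$, while the product $U(J)S(J)$ is rescaled by $i^{-2}$. By (1), $d_u(J)\,d_s(J)=0$ in the limit, as required.

Otherwise $[c,c']$ misses $m$. The triangle with vertices $m,c,c'$ then contains a simple geodesic triangle with vertex $m$. By the first case, each of its sides is locally stable or unstable, hence stable or unstable. Two of the sides are of the same kind. Then $d_u$ or $d_s$ vanishes on all three vertices, so all three sides are of that kind. This proves the claim.

Let $E$ be the limit of the geodesics at height $0$ in the ladders of $p_i,r_i$. It may be empty.

*Claim 2. If $m\in E$, then $\rho_p(m)$ and $\rho_r(m)$ are both of type $+$ or both of type $-$.*

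Suppose not. We first show that, for any bounded sequence of heights, the geodesics of these ladders pass through $m$ in the limit. This is clear if $\rho_p(m)$ or $\rho_r(m)$ is a point. Otherwise suppose that they miss $m$. By (F2), their radial projections converge to a path joining $\rho_p(m)$ to $\rho_r(m)$ and avoiding $m$. This contradicts claim 1. So at every finite height the limit geodesic is $\rho_p(m)\cup\rho_r(m)$.

Let $m_i$ represent $m$, and let $m_i(t)$ be its $d_t$-projection to the geodesic of the ladder at height $t$. This is a continuous path in the ladder. It converges to $m$ uniformly for bounded $t$.

One of the two rays, say $\rho_p(m)$, is not of type $+$. There are two possibilities.

- It is a point. The height of $p_i$ cannot stay bounded, because $p_i$ is mixed. So it tends to $+\infty$, and the endpoint is a negative test at $m_i(t)$ for each fixed $t$.
- It begins with a segment $J$ with $d_s(J)>0$. For very negative $t$, the $d_t$-length of $J$ exceeds 1 and $u_t(J)<1/4$. By (3) and (2), its initial segment of length 1 has $u_t<1/2<s_t$. This again gives a negative test at $m_i(t)$.

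In the same way, since one of the rays is not of type $-$, there is a positive test at $m_i(t')$ for some fixed $t'$. Between heights $t$ and $t'$ the path is neither entirely positive nor entirely negative. So it contains a mixed point, contrary to assumption. This proves the claim.

*Conclusion.* Write $\rho\sim\rho'$ if the two rays share a nondegenerate initial segment, or are both of type $+$, or both of type $-$. This relation is transitive.

For every $m\in Y_\omega$ we have $\rho_p(m)\sim\rho_r(m)$. This is claim 2 if $m\in E$, and it follows from (F2) and claim 1 if $m\notin E$. Similarly $\rho_r(m)\sim\rho_q(m)$. Hence $\rho_p(m)\sim\rho_q(m)$.

Let $E'$ be the limit of the geodesics at height $0$ in the ladders of $p_i,q_i$. For $m\in E'$, the rays $\rho_p(m)$ and $\rho_q(m)$ share no segment, so they have a common type. This type is locally constant on $E'$, hence constant, say $+$. So every subsegment of $E'$ is unstable, and every endpoint of $E'$ has height tending to $-\infty$. Then all tests at $(w_i,t_i)$ are positive. This contradicts the choice of that point. ∎

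Fix $K$ and $C$ as in Proposition 6.2.

**Theorem 6.3.** *There is $D$ with the following property. For any $p,q\in X$, every geodesic $\gamma$ from $p$ to $q$ lies within $D$ of the union of $W(p,q)$ and two vertical segments of the ladder whose endpoints are in $W(p,q)$.*

*Proof.* We first show that $W(p,q)$ is uniformly close to $\gamma$, following [Bo2, Proposition 3.1]. Let $f(n)$ be the supremum of $d_X(w,\gamma)$ over all $p,q,\gamma$ with $d_X(p,q)\le n$ and all $w\in W(p,q)$. Bisect $\gamma$ repeatedly and use Proposition 6.2 and Lemma 6.1. This gives $f(n)=O(\log(n+2))$.

Now let $w\in W(p,q)$, and let $w_0$ be a nearest point of $\gamma$. Put $L=2f(n)+2C+1$. Let $p',q'$ be the points of $\gamma$ at distance $L$ from $w_0$ on either side, stopping at $p$ or $q$ if necessary. Then $w$ is within $2C$ of
$$W(p,p')\cup W(p',q')\cup W(q',q).$$
Suppose it is within $2C$ of the first set. If $p'=p$, that set is $\{p\}$ and $d_X(w,\gamma)\le2C$. If $p'\neq p$, then $w_0$ is within $2f(n)+2C<L$ of the arc from $p$ to $p'$, which is impossible. The third set is treated in the same way. Therefore
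$$f(n)\le2C+f(2L)=O\big(\log(f(n)+2)\big),$$
so $f$ is bounded.

Parametrize the ladder by $[0,1]\times\mathbf R$. By Lemma 6.1, high levels are positive and low levels are negative. So the mixed points separate the top of a large rectangle from its bottom, and hence they contain a continuum joining its two vertical sides. Join this continuum to $p$ and $q$ by vertical segments. These are geodesics with endpoints near $\gamma$, so they stay near $\gamma$.

We have found a connected set which contains $p$ and $q$ and lies in a bounded neighborhood of $\gamma$. Such a set passes boundedly close to every point of $\gamma$. ∎

If $p=(x,0)$ and $q=(y,0)$, then by Lemma 6.1 every mixed point has $|t|\le\log^+d_0(x,y)$. So Theorem 6.3 proves part 3 of Theorem C.

## 7. Continuous extension of the fibers

Fix a base point $o\in Y\subset X$, and let $(\cdot\,|\,\cdot)$ be the Gromov product in $X$ based at $o$.

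**Proposition 7.1.** *There is $C$ so that, if $[x,y]_0$ has $d_0$-distance $R_0\ge2$ from $o$, then*
$$(x|y)\ge\tfrac16\log R_0-C .$$

*Proof.* As in the construction of visual metrics [BH, III.H.3], there is $\epsilon>0$ so that every chain of points satisfies
$$e^{-\epsilon(x_0|x_k)}\le4\sum_i e^{-\epsilon(x_i|x_{i+1})}. \tag{4}$$

Let $z\in Y$ and $R=d_0(o,z)\ge 2$. Let $\gamma$ be an $X$-geodesic from $o$ to $z$, and let $h_j$ be the height of $\gamma(j)$ for integers $j\ge0$. Projecting $\gamma$ to height $0$ gives $R\le\sum_je^{|h_j|+1}$. So there is $j$ with
$$e^{|h_j|}\ge \frac{R}{5(j+1)^2}. \tag{5}$$
Since $|h_j|\le j$, this implies $R\le5e^{3j}$. Put
$$r(z)=\max\Big(1,\ \frac{cR}{(j+1)^2}\Big),$$
where $c\le1/2$ is a small positive constant.

We claim that $d_0(z,z')\le r(z)$ implies $(z|z')\ge j-1$. If $r(z)=1$, this follows from $d_X(o,z)\ge j$. Suppose that $r(z)>1$ and $(z|z')\le j$. By hyperbolicity, $\gamma(j)$ is boundedly close to the $X$-geodesic from $z$ to $z'$. Part 3 of Theorem C gives $|h_j|\le\log r(z)+O(1)$. This contradicts (5) when $c$ is small enough.

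It follows that, whenever $d_0(z,z')\le r(z)$,
$$e^{-\epsilon(z|z')}\ \le\ C\,\frac{r(z)}{R}\,(j+1)^2e^{-\epsilon j}\ \le\ C'\,r(z)\,R^{-1-\epsilon/6}. \tag{6}$$

Walk along $[x,y]_0$ from $x$, taking from each point $z$ a step of length $r(z)$. The last step may be shorter. Since $r(z)\le R/2$, the distance to $o$ changes by at most a factor 2 in each step.

Let $\theta$ be arclength measured from the point nearest $o$. The distance to $o$ is at least $\max(R_0,|\theta|-R_0)$. By (4) and (6),
$$e^{-\epsilon(x|y)}\ \le\ C''\Big(R_0^{-\epsilon/6}+\int_{\mathbf R}\max(R_0,|\theta|-R_0)^{-1-\epsilon/6}\,d\theta\Big)\ =\ O\big(R_0^{-\epsilon/6}\big).\qquad∎$$

### Proof of the main theorem

Suppose that $x_k$ and $y_k$ converge to the same point of $\partial Y$. Then the segments $[x_k,y_k]_0$ leave every bounded set, by convexity. Proposition 7.1 gives $(x_k|y_k)\to\infty$. So the inclusion $Y\to X$ extends continuously to a map $Y\cup\partial Y\to X\cup\partial X$.

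An element of $\pi_1(M)$ shifts heights by a constant, and points at bounded vertical distance have the same limits. So the boundary map is equivariant.

**Case (a).** Here $\partial X=S_\infty$ and $Y\cup\partial Y$ is compact. The image of $\partial Y$ is therefore the limit set of $\pi_1(N)$. This is an infinite normal subgroup, so its limit set is all of $S_\infty$.

**Case (b), with cusps.** Send each cusp point of $Y$ to the corresponding parabolic point. This is continuous on $Y$.

Let $x_k\to\zeta\in\partial Y$, and suppose first that $x_k\in H$. The $X$-geodesics between late terms of the sequence leave every bounded set. By (E2), the hyperbolic geodesics between them leave every compact set. So $x_k$ converges to a point $\Psi(\zeta)\in S_\infty$ which depends only on $\zeta$.

If $x_k\notin H$, replace it by a point of $F$ at bounded $d_0$-distance, on the boundary of the same horoball. These horoballs leave every compact set, so their visual diameters tend to $0$ and the limit is unchanged. Hence $\Psi$ is continuous. Equivariance follows as above, again using (E2).

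It remains to show that every non-parabolic point $\xi$ is in the image. This needs an argument because $Y$ is not locally compact. The limit set of $\pi_1(N)$ is $S_\infty$, so we can choose $x_k\in F\cap H$ converging to $\xi$. By (E2) and (E3), $d_0(o,x_k)\to\infty$.

For a cusp point $c$, let $\theta_t(x)$ be the initial direction of $[c,x]_t$ in the link of $c$. For bounded $t$ the metrics on the link are uniformly comparable. If $[x,y]_t$ misses $c$, then $\theta_t(x)$ and $\theta_t(y)$ are at most $\pi$ apart at height $t$.

*Claim 1. For $|t|\le T$, the distance from $\theta_t(x)$ to $\theta_0(x)$ is bounded independently of $x$.*

Take $r$ large, depending on $T$. Let $z$ be the first point of $[c,x]_t$ with $d_0(c,z)=r$, or $z=x$ if there is none. By Proposition 5.3, in the first case $z$ is within $r/2$ of $[c,x]_0$. So in both cases $\theta_0(z)$ is within $\pi$ of $\theta_0(x)$.

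In a cone neighborhood of $c$, the path $[c,z]_t$ is radial, and $\theta_0$ equals $\theta_t(x)$ on it. The rest of this path has bounded length and stays a definite distance from $c$. So $\theta_0$ varies by a bounded amount along it. This proves the claim.

*Claim 2. For each cusp point $c$, the directions $\theta_0(x_k)$ form a bounded sequence.*

By (E2) and (E3), there are points $w=(x_w,t_w)$, arbitrarily far from the cusp line of $c$, with this property: for large $k$, the $X$-geodesic from $c$ to $x_k$ passes near $w$. By Theorem 6.3, there is then $z_k\in[c,x_k]_{t_k}$ with $(z_k,t_k)$ near $w$. In both statements the bound on the distance is independent of $w$.

Fix $w$ so far from the cusp line that $[z_k,x_w]_{t_k}$ must miss $c$. Then $\theta_{t_k}(x_k)$ is within $\pi$ of $\theta_{t_k}(x_w)$. The heights $t_k$ are bounded, so claim 1 finishes the proof of claim 2.

Now fix a non-principal ultrafilter. Consider the set of $r\ge0$ for which the points at distance $r$ from $o$ on $[o,x_k]_0$ converge in $Y$ along the ultrafilter. It is a closed interval, by convexity and completeness.

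Suppose it has a last point, and let $z$ be the corresponding limit. The initial directions of $[z,x_k]_0$ lie in a compact subset of the link of $z$. This is automatic if $z\in F$, and follows from claim 2 if $z$ is a cusp point. So these geodesics converge throughout a cone neighborhood of $z$, and the interval extends. This is a contradiction.

Hence the segments $[o,x_k]_0$ converge to a ray, with ideal point $\zeta$. By continuity $\Psi(\zeta)=\xi$. This finishes the proof of the main theorem. ∎

## 8. Higher dimensional fibers and Kleinian groups

In dimension 3 much more is known about the extension. Its domain is a circle, and its point preimages are described by the stable and unstable laminations. It is natural to ask how much of this survives.

**Question 1.** In Corollary A, is there a natural compact topology on $\partial_\infty F$ in which it is a 3-sphere and $\Psi$ is still continuous?

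**Question 2.** Are all the identifications made by $\Psi$ generated by collapsing the ideal boundaries of stable and unstable leaves?

**Question 3.** Does every fibration of a finite volume hyperbolic manifold have a non-positively curved pseudo-Anosov monodromy? If not, which intrinsic boundary of the fiber should replace $\partial Y$? The 7-manifolds of [Gu] are a natural test.

## References

[BR] O. Baker, T. Riley, *Cannon–Thurston maps do not always exist*, Forum Math. Sigma 1 (2013).

[Bo1] B. Bowditch, *The Cannon–Thurston map for punctured-surface groups*, Math. Z. 255 (2007).

[Bo2] B. Bowditch, *Uniform hyperbolicity of the curve graphs*, Pacific J. Math. 269 (2014).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[CT] J. Cannon, W. Thurston, *Group invariant Peano curves*, Geom. Topol. 11 (2007).

[DS] C. Druţu, M. Sapir, *Tree-graded spaces and asymptotic cones of groups*, Topology 44 (2005).

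[Fa] B. Farb, *Relatively hyperbolic groups*, Geom. Funct. Anal. 8 (1998).

[Fe] S. Fenley, *Geometry of foliations and flows I: Almost transverse pseudo-Anosov flows and asymptotic behavior of foliations*, J. Differential Geom. 81 (2009).

[FLT] S. Fenley, M. Landry, S. Taylor, *Simultaneous universal circles and continuous extension*, arXiv:2607.05703.

[Fl] W. Floyd, *Group completions and limit sets of Kleinian groups*, Invent. Math. 57 (1980).

[Fr] S. Frankel, *Quasigeodesic flows and sphere-filling curves*, Geom. Topol. 19 (2015).

[Gu] L. Guo, *Infinitely many commensurability classes of hyperbolic 7-manifolds that fiber over the circle*, arXiv:2611.30871.

[IMM] G. Italiano, B. Martelli, M. Migliorini, *Hyperbolic 5-manifolds that fiber over $S^1$*, Invent. Math. 231 (2023).

[Ka] A. Karlsson, *Free subgroups of groups with nontrivial Floyd boundary*, Comm. Algebra 31 (2003).

[Ma] B. Martelli, *A 4-dimensional pseudo-Anosov homeomorphism*, preprint, 2025.

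[Mc] C. McMullen, *The Gauss–Bonnet theorem for cone manifolds and volumes of moduli spaces*, Amer. J. Math. 139 (2017).

[Mi] M. Mitra, *Cannon–Thurston maps for hyperbolic group extensions*, Topology 37 (1998).

[Mj] M. Mj, *Cannon–Thurston maps for surface groups*, Ann. of Math. 179 (2014).

[MP] M. Mj, A. Pal, *Relative hyperbolicity, trees of spaces and Cannon–Thurston maps*, Geom. Dedicata 151 (2011).

[MR] M. Mj, L. Reeves, *A combination theorem for strong relative hyperbolicity*, Geom. Topol. 12 (2008).

[St] M. Stover, *Fibering and pseudo-Anosov homeomorphisms in higher dimensions*, arXiv:2612.41681.

[We] S. Wenger, *Gromov hyperbolic spaces and the sharp isoperimetric constant*, Invent. Math. 171 (2008).
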